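# Cyclotomic even covers and the motivic filtration on K-theory of ring spectra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a motivic filtration on the $p$-adic algebraic $K$-theory and topological cyclic homology of every connective $\mathbf E_n$-ring, $2\le n\le\infty$. It extends the filtrations of Bhatt–Morrow–Scholze, Bouis and Hahn–Raksit–Wilson. The first step is to show that, for a quasisyntomic $\mathbf E_2$-ring, Pstrągowski's even filtration on $\mathrm{THH}$ is compatible with the cyclotomic Frobenius, which solves a problem he posed. The second is a finiteness theorem, which builds the resulting syntomic cohomology in each weight out of finitely many exterior powers of the cotangent complex.

## 1. Introduction

Bhatt–Morrow–Scholze [BMS] filtered the $p$-adic topological cyclic homology of a commutative ring by its syntomic cohomology. Elmanto–Morrow [EM] and Bouis [Bou] used this to extend the motivic filtration on algebraic $K$-theory from smooth rings to all commutative rings. Rognes has conjectured that the $K$-theory of commutative ring spectra carries a motivic filtration too [Rog].

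Two advances point in this direction. Hahn–Raksit–Wilson [HRW] filtered $\mathrm{TC}(R)$ when $R$ is a chromatically quasisyntomic $\mathbf E_\infty$-ring. Pstrągowski's even filtration [Pst] applies to $\mathrm{THH}(R)$ when $R$ is merely $\mathbf E_2$. The latter does not see the Frobenius, and the construction of a filtration on $\mathrm{TC}$ of an $\mathbf E_2$-ring is left open in [Pst, Remark 7.8].

We solve this problem and use the solution to filter $\mathrm{TC}(R;\mathbb Z_p)$ and $K(R;\mathbb Z_p)$. The resulting filtrations

1. exist for every connective $\mathbf E_n$-ring with $2\le n\le\infty$, with no evenness or complete intersection hypothesis,
2. are functorial, multiplicative and exhaustive,
3. agree with the known ones on all discrete commutative rings and on the ring spectra of [HRW],
4. satisfy descent and a vanishing line.

Let $A$ be an $\mathbf E_1$-algebra in cyclotomic spectra, such as $\mathrm{THH}$ of an $\mathbf E_2$-ring. Let $\mathcal C_A$ be the $\infty$-category of cyclotomic $A$-modules which can be built from the modules $\Sigma^{2k}A$ *after forgetting the Frobenius*. A map is a cover if its cofibre lies in $\mathcal C_A$. The underlying spectrum, $\mathrm{TC}^-$, $\mathrm{TP}$ and $\mathrm{TC}$ are then sheaves on a single site.

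**Definition 1.1.** If $F$ is one of these four functors, $\mathrm{fil}^q_{cyc}F(A)$ is the $p$-completion of the value at $A$ of the sheafification of $\tau_{\ge 2q}F$.

Following [HRW], we call a connective $\mathbf E_2$-ring $R$ *quasisyntomic* if $\mathrm{MU}_*R$ is even, has bounded $p$-power torsion, and has cotangent complex over $\mathbb Z$ of Tor-amplitude in $[0,1]$.

**Theorem 1.2** (2.6, 2.7, 3.7). *For an $\mathbf E_2$-ring $R$ there is a natural fibre sequence*
$$\mathrm{fil}^*_{cyc}\mathrm{TC}(R)\to\mathrm{fil}^*_{cyc}\mathrm{TC}^-(R)\xrightarrow{\varphi-\mathrm{can}}\mathrm{fil}^*_{cyc}\mathrm{TP}(R),$$
*whose first term is a lax symmetric monoidal functor to filtered $\mathbf E_1$-rings. If $R$ is quasisyntomic, then*

1. *these filtrations are complete and exhaustive, and $\mathrm{fil}^q_{cyc}\mathrm{TC}(R)$ is $(q-1)$-connective,*
2. *$\mathrm{fil}^*_{cyc}\mathrm{THH}(R)$ is the $p$-completion of Pstrągowski's even filtration,*
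3. *for the $\mathbf E_\infty$-rings of [HRW], they are the $p$-completed motivic filtrations defined there.*

This defines prismatic and syntomic cohomology of $\mathrm{BP}$, of Ravenel's spectra $X(n)$ and of every $\mathbf E_2$-form of $\mathrm{BP}\langle n\rangle$, using only the $\mathbf E_2$-structure.

Definition 1.1 is not the right one beyond the quasisyntomic case. Already for discrete rings one has to use left Kan extension. To control such extensions we prove a finiteness theorem. If $\mathrm{MU}_*R$ is even, let $D_{i,w}(R)$ be the part of internal degree $2w$ of the derived exterior power $L\Lambda^iL_{\mathrm{MU}_*R/\mathrm{MU}_*}$. It is a connective complex of abelian groups.

**Theorem 1.3** (4.6). *On quasisyntomic $\mathbf E_2$-rings, the functor $\mathrm{gr}^q_{cyc}\mathrm{TC}/p$ has a finite filtration whose subquotients are of the form $\Sigma^dD_{i,w}/p$ with $i+w\le q$ and $d\ge q+w-1$.*

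We then resolve an even ring simplicially by polynomial rings, and an arbitrary connective ring cosimplicially by even rings. Theorem 1.3 shows that both steps converge, and we obtain our main result.

**Theorem 1.4** (5.7, 6.2). *Let $2\le n\le\infty$. To a connective $\mathbf E_n$-ring $R$ one can functorially attach a map*
$$\mathrm{fil}^*_{mot}K(R;\mathbb Z_p)\to\mathrm{fil}^*_{mot}\mathrm{TC}(R;\mathbb Z_p)$$
*of $\mathbb N$-indexed filtered $\mathbf E_{n-1}$-rings, which is the cyclotomic trace on $\mathrm{fil}^0$ and has the following properties.*

1. *If $R$ is discrete, the source is the $p$-completed filtration of Bouis and the target is that of Bhatt–Morrow–Scholze.*
2. *If $\mathrm{MU}_*R$ is even, both filtered spectra depend only on the underlying $\mathbf E_2$-ring. If $R$ is quasisyntomic, the target is $\mathrm{fil}^*_{cyc}\mathrm{TC}(R)$.*
3. *The square formed by the filtered traces of $R$ and $\pi_0R$ is cartesian.*
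4. *Both $\mathrm{fil}^q_{mot}\mathrm{TC}(R;\mathbb Z_p)$ and the fibre of $\mathrm{fil}^q_{mot}K(R;\mathbb Z_p)\to\mathrm{fil}^q_{mot}K(\pi_0R;\mathbb Z_p)$ are $(q-1)$-connective. The filtration on $K$-theory is complete if $\pi_0R$ has finite valuative dimension.*
5. *The source satisfies Nisnevich descent and the target satisfies étale descent.*

Setting $\mathrm H^i(R,\mathbb Z_p(q))=\pi_{2q-i}\mathrm{gr}^q_{mot}K(R;\mathbb Z_p)$, we get a motivic spectral sequence
$$\mathrm H^i(R,\mathbb Z_p(q))\Rightarrow K_{2q-i}(R;\mathbb Z_p).$$
It applies, for example, to the truncations of the sphere and to Waldhausen's $A$-theory of any connected loop space.

This supplies a filtration of the kind Rognes predicted, $p$-adically and for all connective rings. We do not treat non-connective rings, integral coefficients, or his predictions about Galois cohomology and duality. When $\mathrm{MU}_*R$ is not even, we do not know whether the filtration depends on $n$.

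Several ideas below come from earlier work.

- The use of a site of modules is due to Pstrągowski. He also announces in [Pst] filtrations on $\mathrm{TC}^-$ and $\mathrm{TP}$ of suitable $\mathbf E_2$-rings, obtained with Raksit by means of a filtered circle.
- Covering $\mathrm{THH}$ by relative $\mathrm{THH}$, and producing a Frobenius by obstruction theory, are taken from [HRW], where both are done for $\mathbf E_\infty$-algebras. That paper also suggests passing to $K$-theory by pullback.
- Filtrations depending on a chosen $\mathrm{MU}$-algebra structure are studied in [AKHW, AK].
- Lemma 4.5 adapts an argument of Antieau–Mathew–Morrow–Nikolaus for discrete rings [AMMN, §5]. Antieau–Riggenbach [AR] proved bounds on syntomic cohomology for the rings of [HRW].
- The convergence argument of §5.2 is in the spirit of Dundas–Rognes [DR]. It parallels an unpublished theorem of Burklund–Krause on the $\mathbf E_\infty$-even filtration [Pst, Remark 8.5].

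### Notation and terminology

We fix a prime $p$ and write $\mathbb T$ for the circle. *Equivariant* means with a Borel $\mathbb T$-action. A *cyclotomic spectrum* is an equivariant spectrum $X$ with an equivariant map $\varphi\colon X\to X^{tC_p}$. We write $U(X)$ for its underlying spectrum and put
$$\mathrm{TC}^-(X)=X^{h\mathbb T},\qquad \mathrm{TP}(X)=(X^{tC_p})^{h\mathbb T},\qquad \mathrm{TC}(X)=\mathrm{fib}(\varphi-\mathrm{can})=\mathrm{map}(\mathbb S,X).$$
If $X$ is bounded below, then $\mathrm{TP}(X)\simeq(X^{t\mathbb T})^\wedge_p$ [NS, Lemma II.4.2]. If $X$ is connective, then $\mathrm{TC}(X)^\wedge_p$ is $(-1)$-connective [CMM, §2].

A spectrum is *even* if its odd homotopy groups vanish. It has *bounded torsion* if each homotopy group has bounded $p$-power torsion. Degree $2w$ is also called *weight* $w$. We write $\mathrm{fil}^*_{ev/A}$ for the even filtration of [Pst]. Large sites are treated as small in a larger universe.

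## 2. The cyclotomic even filtration

We set up the filtration for an arbitrary cyclotomic $\mathbf E_1$-ring $A$, and then compute it under a hypothesis which is verified in §3.

### 2.1. Cellular modules

**Definition 2.1.** Let $s\in\mathbb Z$. An equivariant left $A$-module is *$s$-cellular* if it is the colimit of a continuous well-ordered diagram which starts at $0$ and whose successive cofibres are direct sums of modules $\Sigma^{2k}A$ with $k\ge s$. It is *cellular* if it is $s$-cellular for some $s$.

The $s$-cellular modules are closed under transfinite extensions. Cellular modules are preserved by base-change and by the external tensor product. After forgetting the action they are even flat, so $N\otimes_AE$ is even whenever $E$ is cellular and $N$ is an even right module [Pst, Propositions 4.5, 4.14].

**Lemma 2.2.** *Let $E\to E'$ be a map of equivariant modules with cellular cofibre. If $N^{h\mathbb T}$ is even, then every equivariant module map $E\to N$ extends to $E'$. In particular, if $E$ is even, then $E\to E'$ has an equivariant retraction.*

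*Proof.* The obstruction to extending over a cell $\Sigma^{2k}A$ lies in $\pi_{2k-1}N^{h\mathbb T}=0$, so the first claim follows by transfinite induction. If $E$ is even, then so is $E^{h\mathbb T}$, and we take $N=E$. ∎

**Definition 2.3.** Let $\mathcal C_A$ be the $\infty$-category of cyclotomic left $A$-modules whose underlying equivariant module is cellular. A map in $\mathcal C_A$ is a *cover* if its cofibre lies in $\mathcal C_A$. A *sheaf* is an additive functor $\mathcal C_A\to\mathrm{Sp}$ which preserves those cofibre sequences whose three terms lie in $\mathcal C_A$.

The Frobenius is not required to respect the cells.

**Recollection 2.4.** Covers are stable under pushout and composition, so $\mathcal C_A^{op}$ is an additive $\infty$-site. The proofs of [Pst, Theorem 2.6, Corollary 2.8] apply to any such site. They show that our sheaves are its additive sheaves, and that the sheafification $L$ preserves additivity and is $t$-exact. Thus $L$ preserves functors with $m$-coconnective values. Moreover, every homotopy class of $\mathrm{fib}(X\to LX)(E)$ vanishes on some cover of $E$.

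**Definition 2.5.** For $F\in\{U,\mathrm{TC}^-,\mathrm{TP},\mathrm{TC}\}$ and $E\in\mathcal C_A$, we put
$$\nu^qF=L\tau_{\ge2q}F,\qquad \mathrm{fil}^q_{cyc}F(E)=\nu^qF(E)^\wedge_p .$$
For an $\mathbf E_2$-ring $R$ we take $E=A=\mathrm{THH}(R)$ and write $\mathrm{fil}^*_{cyc}\mathrm{THH}(R)$, $\mathrm{fil}^*_{cyc}\mathrm{TC}(R)$, and so on.

Since $F$ is a sheaf, the cofibre of $\nu^qF\to F$ is $L\tau_{<2q}F$, which is $(2q-1)$-coconnective. So these filtrations are exhaustive.

**Proposition 2.6.** *There is a natural fibre sequence $\nu^q\mathrm{TC}\to\nu^q\mathrm{TC}^-\xrightarrow{\varphi-\mathrm{can}}\nu^q\mathrm{TP}$.*

*Proof.* The cofibre of $\tau_{\ge2q}\mathrm{TC}\to\mathrm{fib}(\tau_{\ge2q}\mathrm{TC}^-\to\tau_{\ge2q}\mathrm{TP})$ is a shift of a subfunctor of $\pi_{2q-1}\mathrm{TC}$. A class in $\pi_{2q-1}\mathrm{TC}(E)$ is a cyclotomic map $\Sigma^{2q-1}A\to E$. It vanishes in the cofibre of that map, which is a cover of $E$. Hence the subfunctor sheafifies to zero. ∎

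### 2.2. Multiplicative properties

Let $\mathcal C$ be the symmetric monoidal $\infty$-category of pairs $(A,E)$ with $E\in\mathcal C_A$. It is a cocartesian fibration over cyclotomic $\mathbf E_1$-rings.

**Proposition 2.7.** *The constructions $(A,E)\mapsto\nu^*F(E)$ are lax symmetric monoidal functors from $\mathcal C$ to filtered spectra, and $\varphi$ and $\mathrm{can}$ are monoidal transformations. The functor $A\mapsto\nu^*\mathrm{TC}(A)$ lifts to a lax symmetric monoidal functor to filtered $\mathbf E_1$-rings.*

*Proof.* The functors $X\colon\mathcal C\to\mathrm{Sp}$ which are sheaves on each $\mathcal C_A$ form a localization of $\mathrm{Fun}(\mathcal C,\mathrm{Sp})$. If $X$ is such a functor, then so is $X(c\otimes-)$ for every $c\in\mathcal C$. Hence the localization is compatible with Day convolution.

Restriction to $\mathcal C_A$ has a right adjoint, which takes $X$ to
$$(A',E)\mapsto\lim_{\mathrm{Map}(A',A)}X(A\otimes_{A'}E).$$
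Both adjoints preserve sheaves, so the localization is computed on each fibre by $L$. Applying it to the lax symmetric monoidal functors $\tau_{\ge2*}F$ gives the first claim.

For the second we follow [Pst, §3]. Let $\mathcal D_A$ be the $\infty$-category of sheaves on $\mathcal C_A$. Let $y(E)=L\tau_{\ge0}\mathrm{map}(E,-)$, so that $\mathrm{map}(y(E),X)\simeq X(E)$. The external tensor product is additive and preserves cofibre sequences in each variable, so [Pst, Construction 3.8] makes $A\mapsto\mathcal D_A$ lax symmetric monoidal.

Taking a finite spectrum with even cells to its dual, with the trivial cyclotomic structure, is a symmetric monoidal functor $\mathrm{Perf}(\mathbb S)_{ev}\to\mathcal C_{\mathbb S}^{op}$. By [Pst, Construction 3.20], the pair $(\mathcal D_A,y(A))$ thereby becomes a pointed module over filtered spectra, lax symmetric monoidally in $A$.

Passing to the filtered endomorphism ring of the base point is right adjoint to the symmetric monoidal functor taking a filtered $\mathbf E_1$-ring to its modules [HA, §4.8.5]. It is therefore lax symmetric monoidal. In filtration $q$, the filtered mapping spectrum from $y(E)$ to $y(A)$ is
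$$\Sigma^{2q}y(\Sigma^{2q}A)(E)=\nu^q\mathrm{TC}(E).$$
The map to it from $\tau_{\ge2*}\mathrm{TC}(E)$ is the counit of a lax symmetric monoidal truncation, so the two monoidal structures agree. ∎

### 2.3. Rings with even covers

Suppose that an equivariant spectrum $E$ is bounded below and even, with bounded torsion. Then $E^{h\mathbb T}$ and $E^{t\mathbb T}$ are even. Their homotopy groups have separated descending filtrations whose subquotients are homotopy groups of $E$, so they receive no non-zero map from $\mathbb Z/p^\infty$. Hence $\mathrm{TC}^-(E)^\wedge_p$ and $\mathrm{TP}(E)$ are even.

**Definition 2.8.** We say that $A$ *has even covers* if it is connective and every $s$-cellular $E\in\mathcal C_A$ admits a cover $E\to E'$ with $(s+1)$-cellular cofibre, such that $E'$ is even with bounded torsion.

**Proposition 2.9.** *Suppose that $A$ has even covers.*

1. *A sheaf which is uniformly bounded above and vanishes on even objects is zero.*
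2. *If $E$ is even and $F\in\{U,\mathrm{TC}^-,\mathrm{TP}\}$, then $\nu^qF(E)\simeq\tau_{\ge2q}F(E)$.*
3. *The four filtrations $\nu^*F(E)$ are complete.*
4. *If $E$ is $s$-cellular, then $\mathrm{fil}^q_{cyc}\mathrm{TC}(E)$ is $(q+s-1)$-connective, and $\mathrm{gr}^q_{cyc}\mathrm{TC}(E)=0$ for $q<s$.*

*Proof.* Let $C^0=E$ be $s$-cellular. Choose cofibre sequences $C^r\to E^r\to C^{r+1}$ as in Definition 2.8, so that $C^r$ and $E^r$ are $(s+r)$-cellular.

(1) For such a sheaf $X$ we have $X(E)\simeq\Sigma^{-r}X(C^r)$ for all $r$, so $X(E)=0$.

(2) The functor $Y=\mathrm{fib}(\tau_{\ge2q}F\to\nu^qF)$ is uniformly bounded above. By Lemma 2.2, a cover between even objects splits equivariantly. So its cofibre is even, and $\tau_{\ge2q}F$ preserves the resulting cofibre sequence. Hence so does $Y$.

If $\pi_{m+1}Y$ vanishes on even objects, it follows that $\pi_mY$ takes covers between even objects to injections. But every class vanishes on some cover, which we can refine to an even one. So $\pi_mY$ vanishes on even objects, and we conclude by descending induction.

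(3) The spectrum $\Sigma^{-r}C^r$ is $(2s+r)$-connective, so $\lim_r\Sigma^{-r}F(C^r)=0$. The cofibre of $\nu^qF\to F$ is uniformly bounded above, so $\lim_r\Sigma^{-r}\nu^qF(C^r)=0$ as well. Thus $\nu^*F(E)$ is the limit of a tower with layers $\Sigma^{-r}\nu^*F(E^r)$. These are complete by (2) and Proposition 2.6.

(4) We have $\mathrm{fil}^q_{cyc}\mathrm{TC}(E^r)\simeq\tau_{\ge2q-1}(\mathrm{TC}(E^r)^\wedge_p)$, and $\mathrm{TC}(E^r)^\wedge_p$ is $(2s+2r-1)$-connective. So the $r$-th layer has connectivity at least $\max(2q,2s+2r)-1-r$. This is at least $q+s-1$ and tends to infinity with $r$. The $q$-th graded piece of the layer vanishes for $q<s+r$. ∎

**Proposition 2.10.** *Suppose that $A$ has even covers.*

1. *There is a natural equivalence $\nu^*U(E)\simeq\mathrm{fil}^*_{ev/A}(E)$.*
2. *Let $A_0\to B$ be a faithfully even flat map of connective cyclotomic $\mathbf E_\infty$-rings, with Amitsur complex $B^\bullet$. Let $A_0\to A$ be a map of cyclotomic $\mathbf E_1$-rings such that $B\otimes_{A_0}A$ is even. Then for $F\in\{U,\mathrm{TC}^-,\mathrm{TP}\}$ we have, compatibly with $\varphi$ and $\mathrm{can}$,*
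$$\nu^*F(E)\simeq\mathrm{Tot}\,\tau_{\ge2*}F(B^\bullet\otimes_{A_0}E).$$

*Proof.* (1) The even filtration preserves cofibre sequences of homologically even modules, so it is a sheaf on $\mathcal C_A$. By [Pst, Proposition 2.23] we have $\tau_{\ge2q}\mathrm{fil}^q_{ev/A}\simeq\tau_{\ge2q}U$. This gives a natural map $\nu^qU\to\mathrm{fil}^q_{ev/A}$ whose fibre is uniformly bounded above. It is an equivalence on even objects by [Pst, Lemma 2.36], so Proposition 2.9(1) applies.

(2) Each $B^r\otimes_{A_0}A$ is even, since $B$ is even flat. Hence so is each $B^r\otimes_{A_0}E$. The functors $(-)^{h\mathbb T}$ and $(-)^{t\mathbb T}$ preserve evenness. On even spectra, $\tau_{\ge2q}$ preserves cofibre sequences and commutes with $p$-completion. So the right hand side is a sheaf in $E$, and it receives a map from $\nu^*F$.

Let $J=\mathrm{cofib}(A_0\to B)$, which is even flat. If $E$ is even, the cofibre sequences
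$$J^{\otimes r}\otimes_{A_0}E\to B\otimes_{A_0}J^{\otimes r}\otimes_{A_0}E\to J^{\otimes r+1}\otimes_{A_0}E$$
consist of even spectra. They are therefore short exact on homotopy groups, also after applying $(-)^{h\mathbb T}$ or $(-)^{t\mathbb T}$. They splice to the augmented normalized complex of $B^\bullet\otimes_{A_0}E$. So the map is an equivalence on graded pieces for even $E$, and hence for all $E$ by Proposition 2.9(1). Both sides are complete. ∎

## 3. Even covers of topological Hochschild homology

Here we prove that $\mathrm{THH}$ of a quasisyntomic $\mathbf E_2$-ring has even covers. We first build the covers equivariantly, and add the Frobenius afterwards.

### 3.1. Polynomial rings

**Recollection 3.1.** Let $(x_i)_{i\in I}$ be variables of non-negative even degrees. There is an $\mathbf E_\infty$-$\mathrm{MU}$-algebra $\mathrm{MU}[x_I]$, graded by polynomial degree, whose homotopy ring is $\mathrm{MU}_*[x_I]$ [HW, §2]. We call these algebras *polynomial*.

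A *relative even cell complex* of $\mathbf E_n$-algebras is a transfinite composite of attachments of $\mathbf E_n$-cells of even dimension. Such a map has the left lifting property against $\pi_*$-surjections of even algebras, since the obstructions lie in the odd homotopy groups of the fibre.

The following is a variant of the even cell structures used in [HW, HRW].

**Lemma 3.2.** *The map $\mathrm{Free}(x_I)\to\mathrm{MU}[x_I]$ of $\mathbf E_2$-rings, and the map $\mathrm{MU}[x_I]\sqcup\mathrm{Free}(y_J)\to\mathrm{MU}[x_I,y_J]$ of $\mathbf E_2$-$\mathrm{MU}$-algebras, are relative even cell complexes.*

*Proof.* Write $P'\to P$ for either map and $k$ for the base ring. We measure connectivity by the sum of the homotopical and polynomial degrees. Then both algebras are connective with $\pi_0=\mathbb Z$.

Let $Q(P)$ be the derived indecomposables of the augmented $\mathbf E_2$-algebra $\mathbb Z\otimes_kP$. Then $\Sigma^2Q(P)$ is its reduced twofold bar construction [GKRW, §13]. The homotopy of $\mathbb Z\otimes_kP$ is polynomial on even classes. So that of the first bar construction is exterior on odd classes, and that of the second is free abelian and even.

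The map $Q(P')\to Q(P)$ is split injective. Indeed, the free generators span the part of polynomial degree one of the indecomposables of $\mathbb Z[x_I]$, respectively $\mathbb Z[y_J]$, and in the second case $\mathrm{MU}[x_I]$ is a retract of $P$. So the cofibre has free, even homotopy.

We now use the Hurewicz theorem for $\mathbf E_2$-algebras [GKRW, §11]. If $\mathrm{cofib}(P'\to P)$ is $m$-connective, then its $\pi_m$ agrees with that of $\mathrm{cofib}(Q(P')\to Q(P))$. Attaching cells along a basis of this group, and proceeding by induction on $m$, builds $P$ from $P'$ using even cells. ∎

**Corollary 3.3.** *A connective even $\mathbf E_2$-ring, or $\mathbf E_2$-$\mathrm{MU}$-algebra, receives a map from $\mathrm{MU}[x_I]$ taking the $x_i$ to any prescribed classes of the right degrees. In particular, a connective $\mathbf E_2$-$\mathrm{MU}$-algebra whose homotopy is polynomial over $\mathrm{MU}_*$ on even generators is polynomial.* ∎

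**Lemma 3.4.** *Let $P=\mathrm{MU}[x_I]$ and $H=\mathrm{THH}(P/\mathrm{MU})$. The augmentation $H\to P$ is the composite of a sequence $H=P^{(0)}\to P^{(1)}\to\cdots$ of equivariant $H$-modules in which $P^{(j)}/P^{(j-1)}$ is a direct sum of modules $\Sigma^{2k}H$ with $k\ge j$.*

*Proof.* The augmentation respects polynomial degree, and $H$ is $\mathrm{MU}$ in polynomial degree zero. Let $M$ be a graded equivariant $H$-module in polynomial degrees $\ge j$. Then the cofibre of $H\otimes_{\mathrm{MU}}M_j\to M$ lies in polynomial degrees $>j$. Iterating this gives an exhaustive filtration of $P$ with subquotients $H\otimes_{\mathrm{MU}}V_j$, where $V_j=(\mathrm{MU}\otimes_HP)_j$.

We have $\pi_*H=\pi_*P\otimes\Lambda(dx_I)$. So the Künneth spectral sequence for $\mathrm{MU}\otimes_HP$ starts with a divided power algebra over $\mathrm{MU}_*$ on classes of degree $|x_i|+2$, and it collapses. Thus $\pi_*V_j$ is free over $\mathrm{MU}_*$ on classes of even degree $\ge2j$. Since $V_j$ is even, a basis lifts to $V_j^{h\mathbb T}$. So $V_j$ is equivariantly a sum of copies of $\Sigma^{2k}\mathrm{MU}$ with trivial action. ∎

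### 3.2. Construction of the covers

An $\mathbf E_2$-$\mathrm{MU}$-algebra map $P\to T$ makes $T$ an $\mathbf E_1$-$P$-algebra, and
$$\mathrm{THH}(T/P)\simeq\mathrm{THH}(T/\mathrm{MU})\otimes_HP.$$
This need not be a ring, but it is an equivariant left $\mathrm{THH}(T/\mathrm{MU})$-module.

**Lemma 3.5.** *Let $R$ be quasisyntomic, $T=\mathrm{MU}\otimes R$, and $P\to T$ a $\pi_*$-surjection from a polynomial algebra. Then $L\Lambda^iL_{\pi_*T/\pi_*P}$ is a flat $\pi_*T$-module placed in degree $i$, and $\mathrm{THH}(T/P)$ is even with bounded torsion.*

*Proof.* By transitivity, $L_{\pi_*T/\pi_*P}$ has Tor-amplitude in $[0,1]$. It is $1$-connective by surjectivity, so it is $\Sigma M$ with $M$ flat. Its exterior powers are $\Sigma^i\Gamma^iM$.

The Whitehead filtrations of $P$ and $T$ give a spectral sequence from the derived Hochschild homology of $\pi_*T$ over $\pi_*P$ to $\pi_*\mathrm{THH}(T/P)$. It converges for connectivity reasons. By the Hochschild–Kostant–Rosenberg filtration, its first page consists of the $\Gamma^iM$ in Hochschild degree $2i$. So it is even, and it has finitely many terms in each total degree. Flat modules over $\pi_*T$ have bounded $p$-power torsion. ∎

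**Theorem 3.6.** *If $R$ is a quasisyntomic $\mathbf E_2$-ring, then $A=\mathrm{THH}(R)$ has even covers.*

*Proof.* Choose $P\to T$ as in Lemma 3.5, using Corollary 3.3. Consider the maps of equivariant $A$-modules
$$A\to\mathrm{MU}\otimes A\simeq\mathrm{THH}(T/\mathrm{MU})\to B:=\mathrm{THH}(T/P).$$
Since $\mathrm{MU}$ has even cells, Lemma 3.4 shows that $B/A$ is $1$-cellular.

Let $E\in\mathcal C_A$ be $s$-cellular. Choose a filtration with $E_{\alpha+1}/E_\alpha=W_\alpha\otimes A$, where $W_\alpha$ is a sum of spheres of even dimension $\ge2s$. Put $E'_\alpha=\bigoplus_{\beta<\alpha}W_\beta\otimes B$, which is even with bounded torsion.

We construct compatible equivariant module maps $f_\alpha\colon E_\alpha\to E'_\alpha$, taking colimits at limit ordinals. The first component of
$$f_{\alpha+1}\colon E_{\alpha+1}\to E'_\alpha\oplus(W_\alpha\otimes B)$$
is an extension of $f_\alpha$, which exists by Lemma 2.2. The second is the composite $E_{\alpha+1}\to W_\alpha\otimes A\to W_\alpha\otimes B$. In the colimit we get $f\colon E\to E'$. Its cofibre is filtered by the modules $W_\alpha\otimes B/A$, so it is $(s+1)$-cellular.

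It remains to give $E'$ a Frobenius. Regard $N=(E')^{tC_p}$ as an equivariant $A$-module through $\varphi\colon A\to A^{tC_p}$. Making $f$ a map of cyclotomic $A$-modules amounts to extending the equivariant module map
$$E\xrightarrow{\varphi}E^{tC_p}\to N$$
along $f$. Since $N^{h\mathbb T}=\mathrm{TP}(E')$ is even, Lemma 2.2 provides such an extension. ∎

**Corollary 3.7.** *Statements (1)–(3) of Theorem 1.2 hold.*

*Proof.* The first two follow from Propositions 2.9 and 2.10(1).

Let $R$ be a chromatically quasisyntomic $\mathbf E_\infty$-ring. Hahn–Raksit–Wilson construct an evenly faithfully flat map $\mathrm{THH}(R)\to B$ of cyclotomic $\mathbf E_\infty$-rings with $B$ connective and even. They show that their filtrations are obtained by totalizing the double-speed Whitehead towers over its Amitsur complex [HRW, §1.3, §4]. This map is faithfully even flat by [Pst, Proposition 6.19], so Proposition 2.10(2) applies.

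To see that the equivalence is natural and multiplicative, note that for any even cyclotomic ring $B'$, all covers in $\mathcal C_{B'}$ split equivariantly. So $\nu^*F(B')=\tau_{\ge2*}F(B')$ for $F\in\{U,\mathrm{TC}^-,\mathrm{TP}\}$. By Proposition 2.7 our filtrations therefore map to the limit over even cyclotomic rings under $\mathrm{THH}(R)$ used in [HRW]. This map is the equivalence above. ∎

## 4. Syntomic cohomology and the cotangent complex

The aim of this section is Theorem 1.3. We first relate the even filtration on $\mathrm{THH}$ to the cotangent complex, and then relate $\mathrm{TC}$ to $\mathrm{THH}$.

### 4.1. Polynomial resolutions

Let $\mathcal P$ be the full subcategory of $\mathbf E_2$-rings spanned by $\mathbb S$ and the polynomial algebras. By Corollary 3.3 it is closed under tensor products. Let $\mathcal P_{\mathrm{MU}}$ be the full subcategory of $\mathbf E_2$-$\mathrm{MU}$-algebras spanned by the polynomial ones.

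A *polynomial resolution* of $T$ is an augmented semisimplicial object $P_\bullet\to T$ with polynomial terms whose matching maps are $\pi_*$-surjective.

**Lemma 4.1.** *A connective even $\mathbf E_2$-ring $T$ has a polynomial resolution. Every such resolution has realization $T$ and is cofinal in $\mathcal P_{/T}$, and $\mathcal P_{/T}$ is sifted.*

*The same holds for $\mathrm{MU}$-algebras and $\mathcal P_{\mathrm{MU}}$. In that case, given $P\to T$ with $P$ polynomial, one can choose $P_\bullet$ under $P$ with terms of the form $P[y_J]$.*

*Proof.* The matching objects are iterated pullbacks along $\pi_*$-surjections of even rings. So they are even and connective, and their formation commutes with $\pi_*$. Lemma 3.2 therefore lets us build $P_\bullet$ inductively. As $\pi_*P_\bullet\to\pi_*T$ is a hypercover, the realization of the underlying spectra is $T$.

Let $X$ be an even cell complex over $T$. By the lifting property, $\mathrm{Map}_{/T}(X,P_\bullet)$ is a hypercover of the point, so its realization is contractible. Taking $X\in\mathcal P$ gives cofinality. Taking $X$ to be a coproduct of two objects of $\mathcal P$ then gives siftedness. ∎

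The same cofinality argument for ordinary graded rings shows that a hypercover by polynomial algebras computes $L\Lambda^iL$.

### 4.2. The Hodge filtration

**Lemma 4.2.** *Let $P$ be polynomial, $P'=P[y_J]$ and $H'=\mathrm{THH}(P'/\mathrm{MU})$. Write $\Omega^i_w$ for the weight $w$ part of $\Omega^i_{\pi_*P'/\pi_*P}$, placed in degree $i+2w$. Then*
$$\pi_*\mathrm{fil}^q_{ev/H'}\mathrm{THH}(P'/P)=\bigoplus_{i+w\ge q}\Omega^i_w\ \subseteq\ \Omega^*=\pi_*\mathrm{THH}(P'/P),$$
*naturally for maps of $\mathbf E_2$-$\mathrm{MU}$-algebras under $P$.*

*Proof.* The identification of $\pi_*H'$ with differential forms uses only the map $P'\to H'$, the circle action and the product. So it is natural for $\mathbf E_2$-maps, and so is the identification of its quotient $\pi_*\mathrm{THH}(P'/P)$.

For a single variable, the cofibre of $\mathrm{THH}(\mathrm{MU}[y]/\mathrm{MU})\to\mathrm{MU}[y]$ is even, and it is even flat by Lemma 3.4. The fibre of this map defines a two-step filtration. Tensoring these filtrations with each other and with $P$ over $\mathrm{MU}$ gives a filtration $X^*$ of $\mathrm{THH}(P'/P)$ by $H'$-modules. It satisfies $\pi_*X^r=\Omega^{\ge r}$. Moreover, $\Sigma^rX^r$ is even flat and $\Sigma^r\mathrm{gr}^rX$ is even.

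The cofibre sequences $\Sigma^rX^r\to\Sigma^r\mathrm{gr}^rX\to\Sigma^{r+1}X^{r+1}$ are preserved by the even filtration. As in Proposition 2.9(3), they exhibit $\mathrm{fil}^q_{ev/H'}X^0$ as the limit of a tower with layers $\tau_{\ge2q-r}\mathrm{gr}^rX$. The spectral sequence of this tower injects into that of $X^*$, which degenerates. ∎

For quasisyntomic $R$ and $A=\mathrm{THH}(R)$, write $G^q(R)=\mathrm{gr}^q_{ev/A}(\mathrm{MU}\otimes A)$. By Proposition 2.10, this is also the $q$-th graded piece of $\nu^*U(\mathrm{MU}\otimes A)$.

**Proposition 4.3.** *The functor $G^q$ has a finite filtration with subquotients $\Sigma^{2q-i}D_{i,q-i}$ for $0\le i\le q$.*

*Proof.* For a connective $\mathbf E_2$-$\mathrm{MU}$-algebra $T$, put $g^q(T)=\mathrm{gr}^q_{ev}\mathrm{THH}(T/\mathrm{MU})$. This vanishes for $q<0$ [Pst, Theorem 8.1]. For $T=\mathrm{MU}\otimes R$ it is $G^q(R)$ [Pst, Theorem 6.14]. By Lemma 4.2, the Whitehead tower of $g^q$ on $\mathcal P_{\mathrm{MU}}$ has subquotients $\Sigma^{2q-i}\Omega^i_{q-i}$. So it suffices to show that $g^q(T)$ is the colimit of $g^q$ over $(\mathcal P_{\mathrm{MU}})_{/T}$.

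Choose a surjection $P\to T$ and a resolution $P_\bullet$ under $P$ as in Lemma 4.1. For $T'$ under $P$, Lemma 3.4 gives a natural finite filtration of $\mathrm{gr}^q_{ev}\mathrm{THH}(T'/P)$, where the even filtration is taken over $\mathrm{THH}(T'/\mathrm{MU})$. Its first term is $g^q(T')$, and its other subquotients are sums of $\Sigma^{2k}g^{q-k}(T')$ with $k\ge1$. By induction on $q$, it is enough to show that
$$X^*:=|\mathrm{fil}^*_{ev}\mathrm{THH}(P_\bullet/P)|\to\mathrm{fil}^*_{ev}\mathrm{THH}(T/P)=\tau_{\ge2*}\mathrm{THH}(T/P)$$
is an equivalence.

It is one on $X^0$, because $\mathrm{THH}(-/\mathrm{MU})$ preserves sifted colimits. By Lemma 4.2, $X^q$ is $q$-connective, and $\mathrm{gr}^qX$ is a finite extension of the spectra $\Sigma^{2q-i}(L\Lambda^iL_{\pi_*T/\pi_*P})_{q-i}$. These lie in degree $2q$ by Lemma 3.5. So $X^*$ is the double-speed Whitehead tower of $X^0$. ∎

**Warning 4.4.** The filtration on $\mathrm{THH}$ is not functorial in $\mathbf E_1$-maps. Looping the collapse map $(S^1)^3\to S^3$ gives an $\mathbf E_1$-map $\mathbb Q[x^{\pm1},y^{\pm1},z^{\pm1}]\to\mathbb Q[u]$ with $|u|=2$. The class $d\log x\,d\log y\,d\log z$ lies in $\mathrm{fil}^3_{ev}$. It is the fundamental class of the constant loops, so its image is non-zero. But $D_{i,w}(\mathbb Q[u])=0$ for $i\ge2$, and $\mathbb S\to\mathrm{MU}$ splits rationally. So $\mathrm{fil}^3_{ev}\mathrm{THH}(\mathbb Q[u])$ is $5$-connective.

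### 4.3. Finiteness of syntomic cohomology

Write $\pi_*\mathrm{MU}^{h\mathbb T}=\mathrm{MU}_*[[t]]$, where $t$ has weight $-1$. Let $v_i$ be the coefficient of $t^{p^i}$ in the $p$-series $[p](t)$. Fix $q\ge0$ and choose $m$ with $M:=p^{m+1}\ge q+3$. We write $-/I$ for derived reduction of graded $\mathrm{MU}_*$-modules modulo the regular sequence $I=(p,v_1,\dots,v_m)$.

**Lemma 4.5.** *Naturally in quasisyntomic $R$, the spectrum $(\mathrm{gr}^*_{cyc}\mathrm{TC}(\mathrm{MU}\otimes A)/I)^q$ is the fibre of a map from $(G^*/I)^q$ to an iterated extension of the spectra $\Sigma^{2q-2j}(G^*/I)^j$, $0\le j\le q$.*

*Proof.* Give $\mathrm{MU}$ the trivial cyclotomic structure. Then $(\mathbb S,\mathrm{MU})$ is a commutative algebra in $\mathcal C$, and $(A,\mathrm{MU}\otimes A)$ is a module over it. We desuspend the $j$-th graded pieces $2j$ times, which turns them into complexes of graded modules over ordinary graded rings.

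Let $N$ and $N'$ be the reductions modulo $I$ of the associated graded objects of $\nu^*\mathrm{TC}^-(\mathrm{MU}\otimes A)$ and $\nu^*\mathrm{TP}(\mathrm{MU}\otimes A)$. By Proposition 2.7 they are modules over $\Lambda=\mathrm{MU}_*[[t]]/I$ and $\Lambda[t^{-1}]$. We claim that the natural maps give
$$N/t\simeq G^*/I,\qquad \lim(\cdots\xrightarrow{t}N_{j+1}\xrightarrow{t}N_j)=0,\qquad \mathrm{can}\colon N[t^{-1}]\simeq N'.$$
Indeed, replace $\mathrm{MU}\otimes A$ by $\mathrm{MU}\otimes E$. Each claim then asserts the vanishing of a uniformly bounded above sheaf in $E$. Each holds for even $E$, so Proposition 2.9(1) applies.

Since $N/t$ vanishes in negative weights, multiplication by $t^j$ identifies $N'_j$ with $N_0$. For $j\ge0$, the canonical map becomes $t^j\colon N_j\to N_0$ and the Frobenius becomes a map $\varphi_j\colon N_j\to N_0$. We must compute the fibre of $t^q-\varphi_q$.

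The Frobenius is semilinear over the map $\Lambda\to\Lambda[t^{-1}]$ which fixes $\mathrm{MU}_*$ and takes $t$ to $[p](t)$. In $\Lambda$ we have $[p](t)=t^Mu$ for some $u$. Therefore
$$\varphi_j\,t\simeq t^{M-1}u\,\varphi_{j+1}.$$
For $k\ge1$ define
$$g_k=t^{(M-2)k-q-1}u^k\varphi_{q+k}\colon N_{q+k}\to N_{q+k+1},\qquad\psi_k=tg_k.$$
The exponent is non-negative by our choice of $M$. The relation above gives $g_kt\simeq\psi_{k+1}$ and $t^{q+1}\psi_1\simeq\varphi_qt$.

The maps $1-\psi_k$ form an endomorphism of the tower $(N_{q+k})_{k\ge1}$. For any $g$, the map $t$ induces an equivalence $\mathrm{fib}(1-gt)\simeq\mathrm{fib}(1-tg)$. So the tower of fibres is constant. Its limit is zero, and hence $1-\psi_1$ is an equivalence.

Finally, we have a natural commutative square expressing
$$(t^q-\varphi_q)\circ t\simeq t^{q+1}\circ(1-\psi_1)\colon N_{q+1}\to N_0 .$$
As $1-\psi_1$ is an equivalence, it identifies $\mathrm{fib}(t^q-\varphi_q)$ with the fibre of a map $N_q/tN_{q+1}\to N_0/t^{q+1}N_{q+1}$. The target is an iterated extension of the $(N/t)_j$ for $0\le j\le q$. ∎

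**Theorem 4.6.** *On quasisyntomic $\mathbf E_2$-rings, $\mathrm{gr}^q_{cyc}\mathrm{TC}/p$ is a finite extension of functors $\Sigma^dD_{i,w}/p$ with $i+w\le q$ and $d\ge q+w-1$.*

*Proof.* Let $\mathcal K_q(e)$ be the class of finite extensions of functors $\Sigma^dD_{i,w}/p$ with $i+w\le q$ and $d\ge q+w+e$. For $a\ge0$ we have $\Sigma^{2a}\mathcal K_{q-a}(e)\subseteq\mathcal K_q(e+a)$.

By Proposition 4.3, $G^j/p\in\mathcal K_j(0)$. Using the Koszul complex on $v_1,\dots,v_m$, we get $(G^*/I)^j\in\mathcal K_j(0)$. Put $Y^*=\mathrm{gr}^*_{cyc}\mathrm{TC}(\mathrm{MU}\otimes A)$. Lemma 4.5 gives $(Y^*/I)^q\in\mathcal K_q(-1)$.

The fibre of $Y^q/p\to(Y^*/I)^q$ is a finite extension of functors $\Sigma^{2a+b}Y^{q-a}/p$ with $a\ge1$ and $b\ge0$. Since $Y^*$ vanishes in negative weights, induction on $q$ gives $Y^q/p\in\mathcal K_q(-1)$.

Now filter $\mathrm{MU}$ by its skeleta. Cells of dimension greater than $2q$ do not contribute to $Y^q$, by Proposition 2.9(4). So the fibre of $\mathrm{gr}^q_{cyc}\mathrm{TC}(A)\to Y^q$ is a finite extension of functors $\Sigma^{2a-1}\mathrm{gr}^{q-a}_{cyc}\mathrm{TC}(A)$ with $a\ge1$. A second induction on $q$ finishes the proof. ∎

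## 5. The motivic filtration of a connective ring spectrum

We extend the filtration on $\mathrm{TC}$ in two steps, first to even rings and then to all connective ones.

### 5.1. Even rings

**Construction 5.1.** For a connective even $\mathbf E_2$-ring $T$, let
$$\mathrm{fil}^*_{an}\mathrm{TC}(T)=\Big(\operatorname*{colim}_{P\in\mathcal P_{/T}}\mathrm{fil}^*_{cyc}\mathrm{TC}(P)\Big)^\wedge_p .$$
By Lemma 4.1 this can be computed from any polynomial resolution.

**Proposition 5.2.**

1. *We have $\mathrm{fil}^0_{an}\mathrm{TC}(T)=\mathrm{TC}(T;\mathbb Z_p)$, and $\mathrm{fil}^q_{an}\mathrm{TC}(T)$ is $(q-1)$-connective. The conclusion of Theorem 4.6 holds for $\mathrm{gr}^q_{an}\mathrm{TC}/p$.*
2. *If $T$ is quasisyntomic, then $\mathrm{fil}^*_{an}\mathrm{TC}(T)\simeq\mathrm{fil}^*_{cyc}\mathrm{TC}(T)$.*
3. *The construction takes even $\mathbf E_n$-rings to filtered $\mathbf E_{n-1}$-rings.*
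4. *On discrete commutative rings it is the Bhatt–Morrow–Scholze filtration.*

*Proof.* (1) As $\mathcal P_{/T}$ is sifted, $|\mathrm{THH}(P_\bullet)|\simeq\mathrm{THH}(T)$. The functor $\mathrm{TC}(-)^\wedge_p$ commutes with this realization, since it is exact and lowers connectivity by at most one. The connectivity bound passes to colimits. Finally, $\mathrm{MU}_*P_\bullet\to\mathrm{MU}_*T$ is a hypercover by polynomial $\mathrm{MU}_*$-algebras. So $|D_{i,w}(P_\bullet)|\simeq D_{i,w}(T)$, and we take the colimit of the filtration of Theorem 4.6.

(2) On $\mathrm{gr}^q/p$, the natural map respects the finite filtrations and is an equivalence on their subquotients. Both sides are complete and $p$-complete.

(3) Let $\mathcal A$ be the $\infty$-category of $p$-complete filtered $\mathbf E_1$-rings. Its tensor product and its forgetful functor preserve sifted colimits. So $\mathcal A$ embeds symmetric monoidally into the cocompletion which preserves its sifted colimits [HA, §4.8.1].

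With values in this cocompletion, the left Kan extension of $\mathrm{fil}^*_{cyc}\mathrm{TC}$ from $\mathcal P$ to all $\mathbf E_2$-rings is lax symmetric monoidal. On even rings the defining colimits are sifted, so it lands in $\mathcal A$ and agrees with Construction 5.1. It remains to view an $\mathbf E_n$-ring as an $\mathbf E_{n-2}$-algebra in $\mathbf E_2$-rings.

(4) For polynomial $\mathbb Z$-algebras this follows from (2), Corollary 3.7 and the comparison with [BMS] in [HRW, §5]. For a discrete ring $k$ we have $\mathrm{MU}_*k=k[b_1,b_2,\dots]$, so $D_{i,w}$ commutes with simplicial resolutions of $k$ by polynomial $\mathbb Z$-algebras. By (1), so does $\mathrm{fil}^*_{an}\mathrm{TC}$ after $p$-completion. It is thus left Kan extended from polynomial $\mathbb Z$-algebras, as is the Bhatt–Morrow–Scholze filtration [AMMN, §5]. ∎

### 5.2. Cosimplicial resolutions

Fix $2\le n\le\infty$. For a cosimplicial spectrum, we write $N^s$ for the $s$-th normalized term. It is the total fibre of the cube of codegeneracies out of degree $s$, and $\mathrm{fib}(\mathrm{Tot}_s\to\mathrm{Tot}_{s-1})\simeq\Sigma^{-s}N^s$.

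**Recollection 5.3.** We use the case $k_V=2|V|-1$ of the higher Blakers–Massey theorem of Ching–Harper [CH, Theorem 1.7]. Let $X$ be a $W$-cube of connective $\mathbf E_n$-rings. Suppose that for each non-empty $V\subseteq W$, the map $\operatorname{colim}_{V'\subsetneq V}X_{V'}\to X_V$ from the colimit in $\mathbf E_n$-rings has $2|V|$-connective cofibre. Then the total fibre of $X$ is $|W|$-connective.

**Proposition 5.4.** *For every connective $\mathbf E_n$-ring $R$ there is a cosimplicial connective even $\mathbf E_n$-ring $T^\bullet$ under $R$ such that*

1. *the latching maps, formed under $R$, are relative even cell complexes,*
2. *$N^sT^\bullet$ is $2s$-connective and $\pi_0T^\bullet=\pi_0R$,*
3. *$R\simeq\mathrm{Tot}\,T^\bullet$.*

*Proof.* Consider an $r$-truncated cosimplicial ring under $R$ whose $k$-th latching map has $(2k+2)$-connective cofibre for all $k\le r$. Recollection 5.3 applies to its cube of cofaces. It shows that $F_r=\mathrm{fib}(R\to\mathrm{Tot}_r)$ is $(r+1)$-connective. The cofibre sequence $F_r\to F_{r-1}\to\Sigma^{-r}N^r$, where $F_{-1}=R$, then shows that $N^r$ is $2r$-connective.

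We build such objects with even terms by induction on $r$. To pass from $r-1$ to $r$, we must factor the map $L^r\to M^r$ from the latching object to the matching object [HTT, §A.2.9].

First apply the previous paragraph to the trivial factorization through $L^r$. By the Dold–Kan correspondence, $L^r\simeq N^r\oplus M^r$ as spectra, and $M^r$ is a sum of copies of the $N^k$ with $k<r$. So $M^r$ is even, and the odd homotopy of $L^r$ lies in degrees $\ge2r+1$.

By repeatedly attaching cells of even dimension $\ge2r+2$, we obtain a map $L^r\to T^r$ to an even ring. Its cofibre is $(2r+2)$-connective. The map to $M^r$ extends over these cells, because $M^r$ is even. This completes the induction, and the first paragraph gives (2) and (3). ∎

**Lemma 5.5.** *For $T^\bullet$ as in Proposition 5.4, we have $N^sD_{i,w}(T^\bullet)=0$ whenever $w<s$.*

*Proof.* Call a cosimplicial connective complex $M^\bullet$ of graded $\mathrm{MU}_*$-modules *steep* if $N^sM$ lies in weights $\ge s$ for all $s$. Steep objects are closed under colimits, and $\mathrm{MU}_*T^\bullet$ is steep.

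We claim that $\Phi_i(M)=L\mathrm{Sym}(M)\otimes L\Lambda^i(M)$, formed over $\mathrm{MU}_*$, is steep if $M$ is. By the Dold–Kan correspondence,
$$M^s\simeq\bigoplus_{J\subseteq\{1,\dots,s\}}M_J,\qquad M_J\simeq N^{|J|}M.$$
The $j$-th direction of the codegeneracy cube projects away the summands with $j\in J$. Expand $\Phi_i(M^s)$ into tensor products of symmetric and exterior powers of the $M_J$. The total fibre consists of the terms in which the sets $J$ that occur cover $\{1,\dots,s\}$. Such a term lies in weights $\ge s$, which proves the claim.

Now resolve $\mathrm{MU}_*T^\bullet$ by the bar construction of the monad $L\mathrm{Sym}=\Phi_0$. Each term has the form $L\mathrm{Sym}(M)$ with $M$ steep, and its $L\Lambda^iL$ is $\Phi_i(M)$. The result follows on taking realizations. ∎

### 5.3. Convergence and descent

**Definition 5.6.** For a connective $\mathbf E_n$-ring $R$, we put
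$$\mathrm{fil}^*_{mot}\mathrm{TC}(R;\mathbb Z_p)=\lim_{R\to T}\mathrm{fil}^*_{an}\mathrm{TC}(T),$$
where the limit is over connective even $\mathbf E_n$-rings under $R$. It is a filtered $\mathbf E_{n-1}$-ring, and it agrees with $\mathrm{fil}^*_{an}\mathrm{TC}(R)$ if $R$ is even.

**Theorem 5.7.**

1. *We have $\mathrm{fil}^0_{mot}\mathrm{TC}(R;\mathbb Z_p)\simeq\mathrm{TC}(R;\mathbb Z_p)$.*
2. *Both $\mathrm{fil}^q_{mot}\mathrm{TC}(R;\mathbb Z_p)$ and the fibre of its map to $\mathrm{fil}^q_{mot}\mathrm{TC}(\pi_0R;\mathbb Z_p)$ are $(q-1)$-connective.*
3. *If $\mathrm{MU}_*R$ is even, the filtration is independent of $n$. If $R$ is quasisyntomic, it is $\mathrm{fil}^*_{cyc}\mathrm{TC}(R)$.*
4. *The filtration satisfies étale descent.*

*Proof.* We omit $\mathbb Z_p$ from the notation. Choose $T^\bullet$ as in Proposition 5.4. For even $T$ under $R$, the simplicial space $\mathrm{Map}_{R/}(T^\bullet,T)$ is a hypercover of the point, by the lifting property of even cells. So its realization is contractible, and cofinality gives
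$$\mathrm{fil}^*_{mot}\mathrm{TC}(R)\simeq\mathrm{Tot}\,\mathrm{fil}^*_{an}\mathrm{TC}(T^\bullet).$$

(1) By the Eilenberg–Zilber decomposition, $N^s$ of the levelwise tensor power $(T^\bullet)^{\otimes k}$ is $2s$-connective. Its totalization is $R^{\otimes k}$, since the maps $R\to\mathrm{Tot}_rT^\bullet$ have connectivity tending to infinity. So the fibre of $R^{\otimes k}\to\mathrm{Tot}_r(T^\bullet)^{\otimes k}$ is $(r+1)$-connective for every $k$.

Realizing the cyclic bar construction, the same holds for $\mathrm{THH}(R)\to\mathrm{Tot}_r\mathrm{THH}(T^\bullet)$. Hence $\mathrm{TC}(R)\to\mathrm{Tot}_r\mathrm{TC}(T^\bullet)$ has $r$-connective fibre, and we pass to the limit.

(2) By Proposition 5.2(1) and Lemma 5.5, $N^s\mathrm{gr}^q_{an}\mathrm{TC}(T^\bullet)/p$ is a finite extension of spectra $\Sigma^dN^sD_{i,w}(T^\bullet)/p$ with $s\le w\le q$ and $d\ge q+w-1$. So it vanishes for $q<s$ and is always $(q+s-1)$-connective.

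The filtration $N^s\mathrm{fil}^*_{an}\mathrm{TC}(T^\bullet)$ is complete and $p$-complete. It follows that the layer $\Sigma^{-s}N^s\mathrm{fil}^q_{an}\mathrm{TC}(T^\bullet)$ is $(\max(q,s)-1)$-connective. This gives the first claim.

For the second it remains to treat $s=0$. The fibre of $D_{i,w}(T^0)\to D_{i,w}(\pi_0R)$ vanishes for $w=0$ and is $(-1)$-connective for $w\ge1$. In the latter case $d\ge q$, which gives the required bound.

(3) If $\mathrm{MU}_*R$ is even, put $Z(R)=\mathrm{Tot}\,\mathrm{fil}^*_{an}\mathrm{TC}(R\otimes\mathrm{MU}^{\otimes\bullet+1})$. This depends only on the underlying $\mathbf E_2$-ring.

The augmented cosimplicial $\mathrm{MU}_*$-algebra $\mathrm{MU}_*R\to\mathrm{MU}_*(R\otimes\mathrm{MU}^{\otimes\bullet+1})$ is split. So each $D_{i,w}$ satisfies descent along $\mathbb S\to\mathrm{MU}$. The finite filtrations of Theorem 4.6 and Proposition 5.2 now show that

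- $Z\simeq\mathrm{fil}^*_{an}\mathrm{TC}$ on even rings,
- $Z\simeq\mathrm{fil}^*_{cyc}\mathrm{TC}$ on quasisyntomic rings,
- $\mathrm{gr}^qZ/p$ has a finite filtration of the same kind, so $Z$ satisfies descent along $\mathbb S\to\mathrm{MU}$.

By the first of these, we have natural maps
$$\mathrm{fil}^*_{mot}\mathrm{TC}(R)\to Z(R)\to\lim_{R\to T}Z(T)\simeq\mathrm{fil}^*_{mot}\mathrm{TC}(R).$$
The composite is an endomorphism of a functor right Kan extended from even rings. It is an equivalence on those, and hence in general. So $\mathrm{fil}^*_{mot}\mathrm{TC}$ is a retract of $Z$ on rings with even $\mathrm{MU}$-homology, and it too satisfies descent along $\mathbb S\to\mathrm{MU}$ there. This says that the first map is an equivalence.

(4) Étale $\mathbf E_n$-rings under a given ring, and maps out of them, are determined by $\pi_0$ [HA, §7.5]. So an étale map $R\to R'$ determines étale maps $T^\bullet\to T'^\bullet$, and $\mathrm{Map}_{R'/}(T'^\bullet,T)\simeq\mathrm{Map}_{R/}(T^\bullet,T)$ for $T$ under $R'$. Thus $T'^\bullet$ computes the filtration of $R'$, functorially in $R'$. We have
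$$D_{i,w}(T'^s)\simeq D_{i,w}(T^s)\otimes_{\pi_0R}\pi_0R',$$
which is an étale sheaf in $R'$. The claim follows from Proposition 5.2(1). ∎

## 6. Algebraic K-theory

It remains to glue the filtration of §5 to the motivic filtration of $\pi_0R$. Here $K$ denotes non-connective $K$-theory.

**Recollection 6.1.** For a commutative ring $k$, Bouis constructs a multiplicative $\mathbb N$-indexed filtration on $K(k)$. It satisfies Nisnevich descent, and it is complete if $k$ has finite valuative dimension [Bou, Theorem C]. By its construction, the cyclotomic trace refines to a multiplicative map from it to the Bhatt–Morrow–Scholze filtration on $\mathrm{TC}(k;\mathbb Z_p)$. We write $\mathrm{fil}^*_{mot}K(k;\mathbb Z_p)$ for its $p$-completion.

**Theorem 6.2.** *For a connective $\mathbf E_n$-ring $R$, the pullback*
$$\mathrm{fil}^*_{mot}K(R;\mathbb Z_p):=\mathrm{fil}^*_{mot}K(\pi_0R;\mathbb Z_p)\times_{\mathrm{fil}^*_{mot}\mathrm{TC}(\pi_0R;\mathbb Z_p)}\mathrm{fil}^*_{mot}\mathrm{TC}(R;\mathbb Z_p)$$
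*is a filtration of $K(R;\mathbb Z_p)$ with the properties stated in Theorem 1.4.*

*Proof.* By Proposition 5.2(4) and Recollection 6.1, the pullback is defined, and it is a filtered $\mathbf E_{n-1}$-ring. The Dundas–Goodwillie–McCarthy theorem [DGM] states that the fibre of $K\to\mathrm{TC}$ takes the same value on $R$ and on $\pi_0R$. Together with Theorem 5.7(1), it identifies $\mathrm{fil}^0$ with $K(R;\mathbb Z_p)$.

Properties (1) and (3) of Theorem 1.4 hold by construction and Proposition 5.2(4). Property (2) is Theorem 5.7(3). Since the square is cartesian, the relative terms of $K$ and $\mathrm{TC}$ agree, so (4) follows from Theorem 5.7(2) and Recollection 6.1. Property (5) follows from Theorem 5.7(4), as the three corners of the pullback are Nisnevich sheaves. ∎
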